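\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\pp}[1]{\par\medskip\refstepcounter{thm}\noindent\textbf{\thethm. #1.}\ }
\numberwithin{equation}{thm}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dist}{dist}

\title{Meromorphic sections of principal bundles over Stein manifolds}
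\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We settle the Grothendieck--Serre problem for the ring $\sO(S)$ of holomorphic functions on a Stein manifold $S$: a generically trivial torsor over $\sO(S)$ under a reductive group scheme is trivial over every semilocalization of this non-Noetherian ring. We deduce this, together with its analogue for parabolic subgroups, from an Oka principle: for a complex linear algebraic group $G$, the existence of a meromorphic section of a holomorphic principal $G$-bundle over $S$ depends only on the homotopy type of $S$ and of the classifying map. The main geometric input is an analytic presentation lemma for arbitrarily singular hypersurfaces, which we prove with random sums of peak functions.
\end{abstract}

\maketitle
\tableofcontents

\section{The Grothendieck--Serre problem for Stein algebras and the main results}

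The Grothendieck--Serre conjecture predicts that a generically trivial torsor under a reductive group over a regular scheme is Zariski locally trivial. After the work of Colliot-Th\'el\`ene--Ojanguren \cite{CTO92} on constant groups, it was proved in equal characteristic by Fedorov--Panin \cite{FP15} and Panin \cite{Pan20}, and for unramified regular rings by Liu \cite{Liu26}. In complex analysis, the role of a smooth affine variety is played by a connected Stein manifold $S$, and that of its function field by the field $\sM(S)=\mathrm{Frac}(\sO(S))$ of meromorphic functions. The problem then takes the following form.

\begin{question}\label{q:main}
For a reductive group scheme $\sG$ over $\sO(S)$, is every $\sG$-torsor over $\sO(S)$ that has an $\sM(S)$-point trivial Zariski locally on $\Spec\sO(S)$?
\end{question}

The local rings of $\sO(S)$ at the points of $S$ are regular, so \cite{FP15} applies to them. The remaining maximal ideals are governed by infinite discrete subsets of $S$, and their local rings are in general not Noetherian. To treat them one has to move the poles of a meromorphic section off infinitely many points at once, although the singularities of the polar divisor at these points may have unbounded complexity. For $\mathrm{PGL}_n$, a positive answer follows from the work of Benoist--Hotchkiss \cite{BH26}, who compute the Brauer group of $\sO(S)$ topologically and show that it injects into that of $\sM(S)$. We know of no earlier answer for, say, the groups $\mathrm{SO}_n$.

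We answer the question for all $S$ and $\sG$. We also obtain the corresponding form of the conjecture of Colliot-Th\'el\`ene and Panin on parabolic subgroups, for which see \cite{Ces22}.

\begin{thm}[\S\ref{pp:alg}]\label{thm:alg}
Let $S$ be a connected Stein manifold, let $\sG$ be a reductive $\sO(S)$-group scheme, and let $R$ be the semilocalization of $\sO(S)$ at finitely many arbitrary prime ideals.
\begin{enumerate}[label={\upshape(\alph*)}]
\item Every $\sG$-torsor over $\sO(S)$ that is trivial over $\sM(S)$ is trivial over $R$.
\item If $\sG_{\sM(S)}$ has a parabolic subgroup of some type, then so does $\sG_R$.
\end{enumerate}
\end{thm}

The group and the torsor are assumed to be defined over $\sO(S)$ itself; we make no claim about torsors that are only defined over $R$. Theorem \ref{thm:alg} comes from the case $f=\id_S$ of the following Oka principle. Its hypothesis on $H$ holds, for instance, when $H$ is trivial or is a parabolic subgroup of a connected $G$.

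\begin{thm}[\S\ref{pp:oka}]\label{thm:oka}
Let $G$ be a complex linear algebraic group and let $H\subset G$ be a closed algebraic subgroup such that $G\to G/H$ has sections Zariski locally. Let $P$ be a holomorphic principal $G$-bundle over any complex manifold $M$ such that $P/H$ has a meromorphic section. Let $S$ be a Stein manifold, let $f\colon S\to M$ be a continuous map, and let $E$ be a holomorphic principal $G$-bundle over $S$ that is topologically isomorphic to $f^*P$. For every closed discrete $\Lambda\subset S$, the bundle $E/H$ has a meromorphic section that is holomorphic at every point of $\Lambda$.
\end{thm}

If $M$ is an Oka manifold, then this follows from the usual Oka principle with interpolation \cite[\S5.4]{For17}, which makes $f$ holomorphic. Our $M$ is arbitrary, and the homotopy class of $f$ need not contain a holomorphic map. The theorem has the following immediate consequence.

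\begin{cor}
Let $S'\to S$ be a homotopy equivalence of Stein manifolds, let $E$ be a holomorphic principal $G$-bundle over $S$, and let $E'$ be a holomorphic bundle over $S'$ that is topologically isomorphic to the pullback of $E$. Then $E/H$ has a meromorphic section if and only if $E'/H$ has one. \qed
\end{cor}

For example, the Witt index over $\sM(S)$ of a holomorphic vector bundle with a nondegenerate quadratic form is a homotopy invariant of the corresponding real vector bundle.

In algebraic geometry, generically trivial torsors are studied through a presentation lemma in the style of Gabber \cite{Gab94}: one reembeds the polar locus of a section, together with its infinitesimal neighborhoods, into an affine space and then uses excision. See \cite{CTO92}, \cite{FP15}, and the excisive reembeddings of \cite[\S3 and \S7]{Ces24}. We need an analytic substitute in which the reembedding is close to the identity.

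\begin{thm}[\S\ref{pp:pres}]\label{thm:pres}
Let $K\subset\bC^n$ with $n\ge2$ be compact and convex, let $\bB\supset K$ be an open ball, and let $X$ be the zero set of a nonzero holomorphic function on a connected open $\Omega_0\supset K$. There are convex opens $K\subset W\Subset\Omega\Subset\Omega_0\cap\bB$ such that for every $\eps>0$ some holomorphic map $p\colon\Omega\to\bC^n$ has the following properties:
\begin{enumerate}[label={\upshape(\roman*)}]
\item $|p(z)-z|<\eps$ for $z\in W$;
\item $p\colon p^{-1}(W)\to W$ is biholomorphic;
\item $p\colon X\cap p^{-1}(\bB)\to\bB$ is finite.
\end{enumerate}
\end{thm}

Pushing a boundary outward with peak functions goes back to L\o w \cite{Low85}. In codimension one it is due to Dor \cite{Dor90} and Hakim \cite{Hak90}, and it was developed further by Drinovec Drnov\v{s}ek--Forstneri\v{c} \cite{DF10}. These works concern smooth domains, whereas the singularities of our $X$ may reach $\partial\Omega$. We use sums of Gaussian peaks, as in Donaldson's \cite{Don96}, and choose their coefficients with the Lov\'asz local lemma.

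In \S\ref{sec:convex} we combine Theorem \ref{thm:pres} with the rationality of $G$ to show that a meromorphic section near a convex set extends to any ball after a small change of coordinates. In \S\S\ref{sec:bump}--\ref{sec:oka} we globalize this by the bump method and by Forstneri\v{c}'s splitting lemma from \cite{For03}. In contrast with the usual proof of the Oka principle, the target manifold $M$ is enlarged at every bump.

\pp{Notation and conventions}
Complex manifolds are Hausdorff, second countable, and of pure dimension. ``Near $K$'' means ``on some open neighborhood of $K$.'' We use Cartan's Theorems A and B freely, as well as Grauert's theorem \cite{Gra58} that topologically isomorphic holomorphic principal bundles over a Stein manifold are holomorphically isomorphic.

Until \S\ref{sec:alg}, we fix $H\subset G$ as in Theorem \ref{thm:oka}. A \emph{meromorphic section} $\tau$ of $P/H$ is given, in a trivialization of $P$ near a point $x$, by a point of the variety $G/H$ with values in the field of meromorphic germs at $x$. Concretely, for a locally closed embedding $G/H\subset\mathbb{P}^l$, it is given by a tuple $[a_0:\dots:a_l]$ of holomorphic functions that lies in $G/H$ on a dense open set. We write $\Pol(\tau)$ for the set of points at which $\tau$ is not a holomorphic section. By choosing the $a_i$ coprime, one sees that $\Pol(\tau)$ is a nowhere dense closed analytic subset and that its formation commutes with pullback along submersions. The section $\tau$ pulls back along every holomorphic map under which the preimage of $\Pol(\tau)$ is nowhere dense.

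\section{An analytic presentation lemma}

To prove Theorem \ref{thm:pres}, we push $X\cap\partial\Omega$ out of $\bB$ in directions that are almost complex tangent to $\partial\Omega$. There is just enough room for this, because these directions have real dimension $2n-2$, while $X\cap\partial\Omega$ has real dimension at most $2n-3$.

\pp{Two standard inputs}\label{pp:inputs}
The first is the Lov\'asz local lemma \cite[Corollary 5.1.2]{AS16}. Suppose that each of finitely many events has probability at most $q$ and is mutually independent of all but at most $D$ of the others. If $e\,q(D+1)\le1$, then with positive probability none of them occurs.

The second concerns a compact subanalytic set $\Sigma$ of dimension at most $d$ in a Euclidean space. By \cite{Kur92}, it is a finite union of graphs of Lipschitz maps over subsets of linear subspaces of dimension at most $d$. Hence, uniformly for $0<s\le r$, its intersection with any ball of radius $r$ contains an $s$-dense subset of cardinality $O((r/s)^d)$.

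\pp{Proof of Theorem \ref{thm:pres}}\label{pp:pres}
Choose a convex open $\Omega$ with a real analytic, strongly convex boundary and a convex open $W$ such that $K\subset W\Subset\Omega\Subset\Omega_0\cap\bB$. The compact real analytic set $\Sigma:=X\cap\partial\Omega$ has dimension at most $2n-3$. Indeed, otherwise it would contain a nonempty open subset of $X$, while $\partial\Omega$ contains no complex curve.

For $a\in\partial\Omega$, let $\nu_a$ be the outer unit normal. Using the Hermitian product, set
\[
\ell_a(z):=\langle z-a,\nu_a\rangle,\qquad T_a:=\{v\in\bC^n \mid \langle v,\nu_a\rangle=0\}.
\]
The map $a\mapsto\nu_a$ is Lipschitz, and there is a $c>0$ such that
\begin{equation}\label{eq:peak}
\re\ell_a(z)\le-c|z-a|^2\ \text{ for } z\in\overline\Omega,\qquad
\re\ell_a(z)\ge-c^{-1}|z-a|^2\ \text{ for } z\in\partial\Omega.
\end{equation}
Let $N$ be large and set
\[
r:=N^{-1/2},\qquad \lambda:=\log N,\qquad \theta:=N^{-1/4}.
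\]
The implied constants below depend only on $\Omega$ and $X$. Choose a maximal $r$-separated subset $\cA\subset\Sigma$, so that $\#\cA=O(N^n)$. For vectors $v_a\in T_a$ with $|v_a|\le1$, set
\[
\Theta(z):=\sum_{a\in\cA}e^{N\ell_a(z)}v_a.
\]

\smallskip\noindent\emph{Step 1: the normal component of $\Theta$ is small.}
Let $z\in\overline\Omega$ and let $b\in\partial\Omega$ be a point nearest to $z$. For $a\in\cA$ we have $|a-b|\le2|z-a|$, so $|\langle v_a,\nu_b\rangle|=|\langle v_a,\nu_b-\nu_a\rangle|=O(|z-a|)$. Since $\cA$ is $r$-separated, \eqref{eq:peak} gives
\begin{equation}\label{eq:normal}
|\langle\Theta(z),\nu_b\rangle|=O\Big(\sum_{a\in\cA}|z-a|\,e^{-c|z-a|^2/r^2}\Big)=O(r).
\end{equation}

\smallskip\noindent\emph{Step 2: for large $N$, the $v_a$ may be chosen so that $|\Theta|\ge N^{-1/3}$ on $\Sigma$.}
Choose the $v_a$ independently, each uniformly distributed in the unit ball of $T_a$. For $b\in\cA$, set
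\[
\Sigma_b:=\{z\in\Sigma\mid |z-b|\le r\},\qquad
\Theta_b(z):=\sum_{a\in\cA,\ |a-b|\le\lambda r}e^{N(\ell_a(z)-\ell_b(z))}v_a.
\]
The $\Sigma_b$ cover $\Sigma$, and the sum that defines $\Theta_b$ has $O(\lambda^{2n})$ terms. By \eqref{eq:peak}, on $\Sigma_b$ we have
\begin{equation}\label{eq:tail}
|e^{N\ell_b}|\ge e^{-1/c},\qquad
|\Theta-e^{N\ell_b}\Theta_b|\le\#\cA\cdot e^{-c(\lambda-1)^2}=O(N^{-1}).
\end{equation}
Each exponent $N(\ell_a-\ell_b)$ in $\Theta_b$ is an affine function with Lipschitz constant $N|\nu_a-\nu_b|=O(\lambda/r)$. On $\Sigma_b$ it takes values in the half-plane $\{\re\le1/c\}$, where the exponential is Lipschitz. Therefore $\Theta_b|_{\Sigma_b}$ has Lipschitz constant $O(\lambda^{2n+1}/r)$, uniformly in the $v_a$.

Let $\mathcal E_b$ be the event that $|\Theta_b|\le\theta$ somewhere on $\Sigma_b$. By the Lipschitz bound and \S\ref{pp:inputs}, there is a subset of $\Sigma_b$ of cardinality $O((\lambda^{2n+1}/\theta)^{2n-3})$, independent of the $v_a$, such that $\mathcal E_b$ forces $|\Theta_b|\le2\theta$ at one of its points. For a fixed $z$, the vector $\Theta_b(z)$ is the sum of $v_b$ and of a vector that does not involve $v_b$. Hence $|\Theta_b(z)|\le2\theta$ has probability at most $(2\theta)^{2n-2}$, and
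\[
\mathrm{Prob}(\mathcal E_b)=O\big(\theta\,\lambda^{(2n+1)(2n-3)}\big).
\]
The event $\mathcal E_b$ is mutually independent of the $\mathcal E_{b'}$ with $|b-b'|>2\lambda r$, that is, of all but $O(\lambda^{2n})$ of the events. The product of $\theta$ with any fixed power of $\lambda$ tends to $0$. Thus, for large $N$, the local lemma supplies $v_a$ for which no $\mathcal E_b$ occurs. For these, \eqref{eq:tail} gives $|\Theta|\ge e^{-1/c}\theta-O(N^{-1})\ge N^{-1/3}$ on $\Sigma$.

\smallskip\noindent\emph{Step 3: conclusion.}
With these $v_a$, let $p$ be the restriction to $\Omega$ of the entire map
\[
z\mapsto z+N^{2/5}\Theta(z).
\]
By \eqref{eq:peak}, as $N\to\infty$ it converges to the identity uniformly on compact subsets of $\Omega$, which gives (i). By Step 2, the entire map moves every point of $\Sigma$ by at least $N^{1/15}$, so it moves $\Sigma$ out of $\overline\bB$ when $N$ is large. Since $X\cap\overline\Omega$ is compact, the map in (iii) is then proper. Its fibers are compact analytic subsets of $\Omega$, so they are finite.

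For (ii), set $d:=\dist(W,\partial\Omega)$, so that $\re\ell_b\le-d$ on $W$ for every $b\in\partial\Omega$. Let $z\in\Omega$ be within $d/2$ of $\partial\Omega$ and let $b\in\partial\Omega$ be nearest to $z$. For large $N$, \eqref{eq:normal} gives
\[
\re\ell_b(p(z))\ge-d/2-O(N^{-1/10})>-d,
\]
so $p(z)\notin W$. Thus $p^{-1}(W)$ lies in the convex open $\{z\in\Omega\mid\dist(z,\partial\Omega)>d/2\}$, which contains $\overline W$. On this open, $p$ converges to the identity together with its derivative. For large $N$, it is therefore injective there and its image contains $W$. \qed

\section{Extending meromorphic sections from convex sets}\label{sec:convex}

A meromorphic section cannot simply be approximated coordinate by coordinate, because this destroys the cancellations among the coordinates and creates new poles. We preserve the cancellations by approximating to high order along a hypersurface, which is possible once that hypersurface has been reembedded.

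\begin{lemma}\label{lem:excise}
In Theorem \ref{thm:pres}, let $X=\{\delta=0\}$ and let $\eps$ be so small that $p(K)\subset W$. For $a\in\sO(\Omega)$ and $k>0$, there are meromorphic functions $a'$ on $\bB$ such that $(a'\circ p-a)/\delta^k$ is holomorphic near $K$ and arbitrarily small on $K$.
\end{lemma}

\begin{proof}
Let $q\colon W\to p^{-1}(W)$ be the inverse of $p$ and let $K'\subset W$ be the convex hull of $p(K)$. The complex subspace $Y\subset p^{-1}(\bB)$ cut out by $\delta^k$ is finite over $\bB$, so $p_*\sO_Y$ is coherent. Let $\mathscr K$ be the kernel of $\sO_\bB\to p_*\sO_Y$ and let $\mathscr I$ be the annihilator of its cokernel. These are coherent ideals. By (ii), over $W$ the ideal $\mathscr K$ is generated by $(\delta\circ q)^k$ and $\mathscr I$ is the unit ideal.

By Theorems A and B, every section near $K'$ of a coherent sheaf on $\bB$ is a finite sum $\sum c_is_i$, where the $s_i$ are global sections and the $c_i$ are holomorphic near $K'$. Since $K'$ is convex, the $c_i$ are uniform limits of polynomials on $K'$. Applied to the section $1$ of $\mathscr I$, this gives an $h\in\Gamma(\bB,\mathscr I)$ with no zeros on $K'$.

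The section $h\cdot a|_Y$ of $p_*\sO_Y$ lies in the image of $\sO_\bB$, so Theorem B lifts it to a $b\in\sO(\bB)$. Then $h\cdot(a\circ q)-b$ is a section of $\mathscr K$ over $W$, and we write it near $K'$ as $\sum c_is_i$ with $s_i\in\Gamma(\bB,\mathscr K)$. For polynomials $c_i'$ that are close to the $c_i$ on $K'$, set $a':=(b+\sum c_i's_i)/h$. Near $K'$ we have
\[
\frac{a'-a\circ q}{(\delta\circ q)^k}=\sum_i(c_i'-c_i)\,\frac{s_i}{h\cdot(\delta\circ q)^k},
\]
and the fractions on the right are holomorphic. It remains to compose with $p$.
\end{proof}

\begin{defn}
A \emph{marked bundle} $\xi=(P,\tau)$ over a complex manifold is a holomorphic principal $G$-bundle $P$ with a meromorphic section $\tau$ of $P/H$. Marked bundles pull back along submersions and glue along open covers.
\end{defn}

\begin{prop}\label{prop:convex}
Let $\xi$ be a marked bundle near a compact convex $K\subset\bC^n$ with $n\ge2$, and let $\bB\supset K$ be an open ball. For every $\eps>0$, there are a marked bundle $\eta$ over $\bB$ and an injective holomorphic map $p$ from a neighborhood of $K$ to $\bB$ such that $|p-\id|<\eps$ on $K$ and $p^*\eta\simeq\xi$ near $K$.
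\end{prop}

\begin{proof}
By Grauert's theorem, the bundle is trivial over a convex open $\Omega_0\supset K$, so $\xi$ amounts to a meromorphic map $\tau$ from $\Omega_0$ to $G/H$. The identity component of $G$ is a rational variety. By translation, $G$ is therefore covered by open immersions
\[
\gamma\colon\{\Delta\ne0\}\hookrightarrow G,\qquad \Delta\in\bC[x_1,\dots,x_m].
\]
Using a Zariski local section of $G\to G/H$ and a suitable such chart, we may write $\tau=\gamma(u)H$ for some $u\in\sM(\Omega_0)^m$ with $\Delta(u)\ne0$. Choose a nonzero $\delta\in\sO(\Omega_0)$ such that $a:=\delta u$ and $\delta/\Delta(u)$ are holomorphic.

Embed $G$ as a closed subgroup of some $\mathrm{GL}_l$ and write $\gamma=\Pi/\Delta^j$ with a polynomial matrix $\Pi$. The entries of $u$, of $\Delta(u)^{-1}$, and of $\Pi(u)^{-1}$ lie in $\sO(\Omega_0)[1/\delta]$. Thus, for a large $k$, the expressions
\[
\Delta(u+\delta^kw)\Delta(u)^{-1}-1\qquad\text{and}\qquad \Pi(u+\delta^kw)\Pi(u)^{-1}-1
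\]
are polynomials in $w\in\bC^m$ with holomorphic coefficients and no constant term. Consequently, if $w$ is holomorphic near $K$ and small enough on $K$, then
\begin{equation}\label{eq:gauge}
g:=\gamma(u+\delta^kw)\,\gamma(u)^{-1}
\end{equation}
is a holomorphic map to $\mathrm{GL}_l$ near $K$. It takes values in $G$ on a dense subset, and hence everywhere.

Apply Theorem \ref{thm:pres} to $X=\{\delta=0\}$, after decreasing $\eps$ so that $p(K)\subset W$. By Lemma \ref{lem:excise}, there are $a'\in\sM(\bB)^m$ and $\delta'\in\sM(\bB)$ such that
\[
a'\circ p=a+\delta^{k+2}w_1,\qquad \delta'\circ p=\delta+\delta^{k+2}w_0,
\]
where $w_0$ and $w_1$ are holomorphic near $K$ and arbitrarily small on $K$. The tuple $u':=a'/\delta'$ satisfies
\[
u'\circ p=u+\delta^kw\qquad\text{with}\qquad w=\frac{\delta w_1-aw_0}{1+\delta^{k+1}w_0}.
\]
This $w$ is again holomorphic near $K$ and arbitrarily small on $K$. In particular, $\Delta(u')\ne0$. Let $\eta$ be the trivial bundle over $\bB$ marked by $\gamma(u')H$. Left multiplication by the map \eqref{eq:gauge} is an isomorphism from $\xi$ to $p^*\eta$ near $K$.
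\end{proof}

\section{Enlarging the target across a convex bump}\label{sec:bump}

In this section we fix a connected Stein manifold $S$ of dimension $n\ge1$ and a topological principal $G$-bundle $Q$ over it. We keep track of maps of bundles, and not only of maps of their bases, because two bundles that are isomorphic over every compact subset of $S$ need not be isomorphic over $S$.

\begin{defn}
A \emph{model} is a triple $(M,\xi,\Phi)$, where $M$ is a complex manifold of positive dimension, $\xi=(P,\tau)$ is a marked bundle over $M$, and $\Phi\colon Q\to P$ is a continuous $G$-equivariant map. The model is \emph{holomorphic near} a subset of $S$ if the map $f\colon S\to M$ covered by $\Phi$ is.

We equip $M$ with a complete Riemannian metric and $P$ with a smooth connection. We also equip $P$ with a $G$-invariant metric for which $P\to M$ is a Riemannian submersion; such a metric is complete. The distance between two equivariant maps $Q\to P$ is then a function on $S$.

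For a compact $L\subset S$, a model $(M',\xi',\Phi')$ with base map $f'$ is \emph{$\eps$-close to $(M,\xi,\Phi)$ over $L$} if there are an open $M^\circ\subset M'$ containing $f'(L)$, a holomorphic submersion $\rho\colon M^\circ\to M$, and an isomorphism $\xi'|_{M^\circ}\simeq\rho^*\xi$ such that
\[
\dist(\rho\circ\Phi',\Phi)<\eps\quad\text{over } L.
\]
Here $\rho$ also denotes the induced map of bundles.
\end{defn}

\pp{Two elementary observations}\label{pp:obs}
First, suppose that a second model is $\eps$-close to a first one over $L$ and that a third one is $\eps'$-close to the second over $L$. If $\eps'$ is small enough, then, by compactness, the third is $\eps$-close to the first over $L$.

Second, let $g$ be a continuous map from a neighborhood of $L$ to $M$ that is uniformly close to $f$ on $L$. Near $L$, we may move $f$ to $g$ along short geodesics and lift this motion to $\Phi$ by parallel transport. After cutting off the time parameter, we obtain a model $(M,\xi,\Phi')$ whose base map equals $g$ near $L$. As $g$ tends to $f$ on $L$, the map $\Phi'$ tends to $\Phi$ over $L$.

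\begin{lemma}[{\cite[Theorem 4.1]{For03}}]\label{lem:split}
Let $A$ and $B$ be compact subsets of a complex manifold $Z$ such that $A\cup B$ has a basis of Stein neighborhoods and $\overline{A\setminus B}\cap\overline{B\setminus A}=\emptyset$, and let $\widetilde C\supset A\cap B$ be open. For every injective holomorphic $p\colon\widetilde C\to Z$ that is uniformly close enough to the identity, there are injective holomorphic maps $\alpha$ and $\beta$ to $Z$, defined near $A$ and $B$ respectively, such that $p\circ\alpha=\beta$ near $A\cap B$. They may be taken arbitrarily close to the identity if $p$ is close enough to it. \qed
\end{lemma}

\begin{defn}
A compact $B\subset S$ is a \emph{convex bump} on a compact $A\subset S$ if the following hold: $A$ and $A\cup B$ are strongly pseudoconvex domains with $\mathcal C^2$ boundary; $\overline{A\setminus B}\cap\overline{B\setminus A}=\emptyset$; and $B$ and $A\cap B$ are nonempty and convex in some holomorphic coordinates near $B$.
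\end{defn}

\begin{prop}\label{prop:bump}
Let $B$ be a convex bump on $A$ and let $(M,\xi,\Phi)$ be a model that is holomorphic near $A$. For every $\eps>0$, some model that is holomorphic near $A\cup B$ is $\eps$-close to it over $A$.
\end{prop}

\begin{proof}
Set $C:=A\cap B$ and $m:=\dim M$. We also write $\xi$ for its pullback to $S\times M$.

\smallskip\noindent\emph{Step 1: a marked bundle over a thickening of $A\cup B$.}
Over a Stein neighborhood of $A$, the graph of $f$ is a Stein submanifold. By the tubular neighborhood theorem \cite[\S\S3.2--3.3]{For17}, there are an open neighborhood $U$ of the zero section of $f^*TM$ and a holomorphic open embedding
\[
\iota\colon U\hookrightarrow S\times M
\]
over $S$ that maps the zero section onto the graph. The vector bundle $f^*TM$ is trivial near the convex set $C$. We may therefore glue its restriction to a small neighborhood of $A$ with the trivial bundle near $B$. Let $Z$ be the total space of the resulting vector bundle, and view $A$ and $B$ as subsets of its zero section. Then $A\cup B$ has a basis of Stein neighborhoods in $Z$, and the part of $Z$ over a neighborhood of $B$ is identified with an open subset of $\bC^{n+m}$.

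In these coordinates, choose a bounded convex open $\widetilde C\supset C$ whose closure $K$ lies in $U$, and an open ball $\bB\supset K\cup B$. Proposition \ref{prop:convex} gives a marked bundle $\eta$ over $\bB$ and an injective holomorphic $p\colon\widetilde C\to Z$, arbitrarily close to the identity, with $p^*\eta\simeq\iota^*\xi$. Let $\alpha$ and $\beta$ be as in Lemma \ref{lem:split}. Near $C$ we have
\[
\beta^*\eta=\alpha^*p^*\eta\simeq\alpha^*\iota^*\xi.
\]
Thus, for small enough open neighborhoods $V_A$ and $V_B$ of $A$ and $B$ in $Z$, the marked bundles $\alpha^*\iota^*\xi$ over $V_A$ and $\beta^*\eta$ over $V_B$ glue to a marked bundle $\zeta$ over $V:=V_A\cup V_B$. The open embedding
\[
\varphi:=\iota\circ\alpha\colon V_A\hookrightarrow S\times M
\]
satisfies $\varphi^*\xi=\zeta|_{V_A}$, and $\varphi|_A$ is arbitrarily close to the map $x\mapsto(x,f(x))$.

\smallskip\noindent\emph{Step 2: the new target.}
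Gluing $V$ to $S\times M$ along $\varphi$ need not give a Hausdorff space, so we use a double mapping cylinder. With $t$ denoting a complex variable, set
\[
M_1:=S\times M\times\{\re t<1\},\qquad M_2:=V_A\times\bC,\qquad M_3:=V\times\{\re t>2\}.
\]
Form $M'$ by gluing $M_2$ to $M_1$ along $\varphi\times\id$ over $\{\re t<1\}$, and to $M_3$ along the inclusion over $\{\re t>2\}$. The parts of $M'$ where $\re t<2$ and $\re t>1$ are open subsets of $S\times M\times\bC$ and of $V\times\bC$, respectively. Hence $M'$ is Hausdorff.

The pullbacks of $\xi$ and $\zeta$ glue to a marked bundle $\xi'=(P',\tau')$ over $M'$. The subset $M^\circ:=M_1\cup M_2$ is open in $S\times M\times\bC$, and its projection $\rho\colon M^\circ\to M$ is a submersion with $\rho^*\xi=\xi'|_{M^\circ}$.

\smallskip\noindent\emph{Step 3: the new map.}
Let $f_0\colon S\to M_1$ be the map $x\mapsto(x,f(x),0)$. It is covered by a unique $\Phi_0\colon Q\to P'$ with $\rho\circ\Phi_0=\Phi$. Let $D\subset S$ be obtained from $A\cup B$ by adding a closed collar that is thin enough for $D\subset V$. The map
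\[
f_1\colon D\to M_3,\qquad x\mapsto(x,3)
\]
is holomorphic in the interior of $D$.

Over $A$, we join $f_0$ to $f_1$ inside $M^\circ$ as follows. We first move $(x,f(x))$ to $\varphi(x)$ along a short geodesic while keeping $t=0$, and we then move $t$ from $0$ to $3$ inside $M_2$. We lift this homotopy to equivariant maps starting from $\Phi_0$, by parallel transport for the connection pulled back from $P$. If $\alpha$ is close enough to the identity, then the resulting map $\Phi_1$ satisfies $\dist(\rho\circ\Phi_1,\Phi)<\eps$ over $A$.

Since $B$ and $C$ are convex, there is a retraction $r\colon D\to A$ that is homotopic to $\id_D$ relative to $A$. The concatenation
\[
f_0|_D\simeq f_0\circ r\simeq f_1\circ r\simeq f_1
\]
extends the homotopy over $A$, up to reparametrization, to a homotopy over $D$. The inclusion $A\subset D$ is a cofibration. By the relative covering homotopy theorem, the homotopy over $D$ therefore lifts to equivariant maps $\Phi_s\colon Q|_D\to P'$, for $s\in[0,1]$, that start from $\Phi_0$ and extend the lifts over $A$.

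Choose a continuous $\chi\colon S\to[0,1]$ that equals $1$ near $A\cup B$ and is supported in the interior of $D$. Define $\Phi'$ to be $\Phi_{\chi(x)}$ over $x\in D$ and to be $\Phi_0$ elsewhere. Then $(M',\xi',\Phi')$ is the required model.
\end{proof}

\section{The Oka principle for meromorphic sections}\label{sec:oka}

We iterate Proposition \ref{prop:bump} along an exhaustion of $S$. The geometry needed for this is the same as for the usual Oka principle, and we record it in the following form. We call a pair of compact sets $A\subset A^+\subset S$ a \emph{Mergelyan pair} if every continuous map from $S$ to a complex manifold that is holomorphic near $A$ is a uniform limit on $A^+$ of maps that are holomorphic near $A^+$.

\begin{lemma}[{\cite[\S3.8, \S3.11, and \S\S5.10--5.11]{For17}}]\label{lem:exhaust}
A Stein manifold $S$ has an exhaustion $\emptyset=L_0\subset L_1\subset\cdots$ by compact $\sO(S)$-convex sets, each contained in the interior of the next, with the following property. Let $\mathcal C$ be a collection of compact sets containing $L_j$ such that $L_j\in\mathcal C$ and, for every $A\in\mathcal C$,
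\begin{enumerate}[label={\upshape(\arabic*)}]
\item every compact set between $L_j$ and a suitable neighborhood of $A$ lies in $\mathcal C$;
\item $A\cup B\in\mathcal C$ for every convex bump $B$ on $A$;
\item $A^+\in\mathcal C$ for every Mergelyan pair $A\subset A^+$.
\end{enumerate}
Then $L_{j+1}\in\mathcal C$.
\end{lemma}

\begin{proof}
We recall how this is contained in the cited sections. The $L_j$ are regular sublevel sets of a strongly plurisubharmonic Morse exhaustion whose critical points are in normal form, with at most one critical point between consecutive sets. A noncritical strongly pseudoconvex extension is a finite succession of convex bumps, so it is handled by (2).

To cross a critical point, one attaches a totally real disc to a sublevel set just below the critical level, which gives a Mergelyan pair. Every neighborhood of the union contains a strongly pseudoconvex domain that contains $L_j$ and that has a noncritical extension containing a sublevel set above the critical level. Thus one applies (3), (1), (2), and (1) again.
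\end{proof}

\pp{Proof of Theorem \ref{thm:oka}}\label{pp:oka}
We may assume that $S$ is connected and of positive dimension and that $\Lambda\ne\emptyset$. After replacing $M$ by $M\times\bC$, the hypothesis provides a model $(M_0,\xi_0,\Phi_0)$ for the topological bundle $Q$ underlying $E$. We will construct models $(M_j,\xi_j,\Phi_j)$, with $\xi_j=(P_j,\tau_j)$ and with base maps $f_j$, such that
\begin{itemize}
\item $f_j$ is holomorphic near $L_j$ and $f_j(\Lambda\cap L_j)\cap\Pol(\tau_j)=\emptyset$;
\item the model with index $j+1$ is $\eps_j$-close over $L_j$ to the one with index $j$, by means of a submersion $\rho_j\colon M_{j+1}^\circ\to M_j$.
\end{itemize}
Here $\eps_j>0$ may be prescribed once the models with index at most $j$ are known.

For the inductive step, let $\mathcal C$ consist of the compact $A\supset L_j$ such that some model that is holomorphic near $A$ is $\eps_j$-close over $L_j$ to the $j$-th one. This collection contains $L_j$ and satisfies (1) of Lemma \ref{lem:exhaust}. It satisfies (2) by Proposition \ref{prop:bump} and \S\ref{pp:obs}, and it satisfies (3) by \S\ref{pp:obs}. We thus obtain a model that is holomorphic near $L_{j+1}$.

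It remains to move the image of the finite set $\Lambda\cap L_{j+1}$ off the nowhere dense polar set. Through a tubular neighborhood of the graph, small holomorphic sections of $f_{j+1}^*TM_{j+1}$ near $L_{j+1}$ give holomorphic perturbations of $f_{j+1}$. By Theorem B, such sections may be given any sufficiently small values on a finite set. A suitable perturbation and \S\ref{pp:obs} complete the inductive step.

To specify the $\eps_j$, choose $c_i>0$, once the $i$-th model has been built, with the following property. Every equivariant map over $L_i$ that is within $c_i$ of $\Phi_i$ covers a map that sends $\Lambda\cap L_i$ off $\Pol(\tau_i)$ and, if $i>0$, sends $L_{i-1}$ into $M_i^\circ$. For $i\le j$, consider
\[
\Phi_{ij}:=\rho_i\circ\dots\circ\rho_{j-1}\circ\Phi_j\colon Q|_{L_i}\to P_i.
\]
By induction and compactness, we may choose $\eps_j$ so small that, for every $i\le j$, the map $\Phi_{i,j+1}$ is defined and is within $2^{-j-1}c_i$ of $\Phi_{ij}$.

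Then the $\Phi_{ij}$ converge uniformly, as $j\to\infty$, to equivariant maps $\Psi_i\colon Q|_{L_i}\to P_i$ that are within $c_i$ of $\Phi_i$. Their base maps $g_i$ are holomorphic in the interior of $L_i$. By the choice of the $c_i$,
\[
\rho_i\circ\Psi_{i+1}=\Psi_i\ \text{ over } L_i\qquad\text{and}\qquad g_i(\Lambda\cap L_i)\cap\Pol(\tau_i)=\emptyset.
\]
The holomorphic bundles $g_i^*P_i$ over the interiors of the $L_i$ therefore glue, by means of the $\rho_i$, to a holomorphic principal $G$-bundle $E'$ over $S$. The $\Psi_i$ glue to a topological isomorphism $Q\simeq E'$, so $E'\simeq E$ holomorphically by Grauert's theorem.

Since the $\rho_i$ are submersions, the sets $g_i^{-1}(\Pol(\tau_i))$ glue to a closed analytic subset of $S$. This subset misses $\Lambda$, so it is nowhere dense in the connected manifold $S$. Consequently, the pullbacks $g_i^*\tau_i$ are defined, and they glue to a meromorphic section of $E'/H\simeq E/H$ that is holomorphic at every point of $\Lambda$. \qed

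\section{Torsors over Stein algebras}\label{sec:alg}

To return to $\Spec\sO(S)$, we use the following well-known link between maximal ideals and discrete sets. Recall that, by Theorem B, finitely many holomorphic functions on a Stein manifold that have no common zero generate the unit ideal.

\begin{lemma}\label{lem:max}
For a Stein manifold $S$, every maximal ideal $\mathfrak m\subset\sO(S)$ contains a finitely generated ideal whose zero set is discrete.
\end{lemma}

\begin{proof}
Choose a finitely generated $I\subset\mathfrak m$ whose zero set has the least possible dimension, and suppose that this dimension is positive. On each positive-dimensional irreducible component of the zero set, choose points $x_i$ and $y_i$, all distinct. They form a closed discrete set, so some $a\in\sO(S)$ satisfies $a(x_i)=0$ and $a(y_i)=1$. The ideal $\mathfrak m$ contains either $a$ or some $1-ab$. Neither function vanishes identically on any of these components, which contradicts the choice of $I$.
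\end{proof}

\begin{prop}\label{prop:alg}
Let $S$ be a connected Stein manifold, let $H\subset G$ be as in Theorem \ref{thm:oka}, and let $E$ be a $G$-torsor over $\sO(S)$. If $E/H$ has an $\sM(S)$-point, then it has a point over every semilocalization of $\sO(S)$.
\end{prop}

\begin{proof}
It suffices to treat the semilocalization at maximal ideals $\mathfrak m_1,\dots,\mathfrak m_k$. Let $\Lambda$ be the union of the discrete sets that Lemma \ref{lem:max} attaches to them. A function with no zeros on $\Lambda$ lies in none of the $\mathfrak m_i$.

By Chevalley's theorem, $G/H$ is an orbit in the projective space of a representation of $G$. Twisting this representation by $E$ gives a direct summand of a finite free $\sO(S)$-module. Hence $E/H$ is the locus, in a closed subscheme of some $\mathbb{P}^l_{\sO(S)}$, where finitely many forms $F_j$ of positive degree do not all vanish.

The analytification of $E$ is a holomorphic principal $G$-bundle over $S$ whose quotient by $H$ has a meromorphic section. By Theorem \ref{thm:oka} with $f=\id_S$, this quotient has a meromorphic section $\sigma$ that is holomorphic along $\Lambda$. The vectors proportional to $\sigma$ form a coherent subsheaf of $\sO_S^{l+1}$. By Theorem B, this subsheaf has a global section $s$ that vanishes at no point of $\Lambda$. The functions $F_j(s)$ then have no common zero on $\Lambda$, so the ideal that they generate contains a $g$ with $g|_\Lambda=1$. The tuple $s$ defines an $\sO(S)[1/g]$-point of $E/H$, and $g$ lies in none of the $\mathfrak m_i$.
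\end{proof}

\pp{Proof of Theorem \ref{thm:alg}}\label{pp:alg}
Let $G_0$ be the complex reductive group of the same type as $\sG$. The normal domain $\sO(S)$ is a filtered union of normal $\bC$-algebras of finite type, and $\sG$ descends to one of them. Over a connected normal Noetherian scheme, a torsor under the constant group $\mathrm{Out}(G_0)$ has finite monodromy. Let $\Gamma\subset\mathrm{Out}(G_0)$ be the resulting finite monodromy group of $\sG$ over $\sO(S)$, and let $A\subset\mathrm{Aut}(G_0)$ be its preimage. Then $A$ is a linear algebraic group and $\sG$ is the twist of $G_0$ by an $A$-torsor $T\subset\underline{\mathrm{Isom}}(G_0,\sG)$.

For (a), let $E$ be a $\sG$-torsor. The formula
\[
(e,t)\cdot(g,a):=(e\cdot t(g),\,t\circ a)
\]
makes $E\times T$ a torsor under $G_0\rtimes A$ whose quotient by $A$ is $E$. The map $G_0\rtimes A\to(G_0\rtimes A)/A$ has a section, so Proposition \ref{prop:alg} applies and gives the claim.

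For (b), the type in question is an $\sM(S)$-point of a finite \'etale $\sO(S)$-scheme. By normality, it extends over $\sO(S)$, so it corresponds to a $\Gamma$-invariant type of parabolic subgroups of $G_0$. Thus $A$ acts transitively on the variety of parabolic subgroups of $G_0$ of this type. Let $H\subset A$ be the stabilizer of one of them. By the Bruhat decomposition of $G_0$, the map $A\to A/H$ has sections Zariski locally. Since $T/H$ is the scheme of parabolic subgroups of $\sG$ of the given type, Proposition \ref{prop:alg} applies again. \qed

\end{document}
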